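# A bound for the spectral average of analytic ranks on $\mathbf{SO}(2n+1)$ for prime levels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We establish a mean value formula for Hecke operators on a definite $\mathbf{SO}(2n+1)$ of principal level $q$, valid beyond the square root of the conductor of the standard $L$-functions. We deduce, for every $n$ and without any hypothesis on the zeros, that the central order of vanishing of these $L$-functions has a bounded average, and even a bounded exponential moment.

## 1. Introduction

The order of vanishing of a motivic $L$-function at the central point, its analytic rank, is conjecturally the rank of a Selmer group. For a single $L$-function of conductor $N$ the general bound is $O(\log N)$, whereas the average over a natural family is expected to be bounded ([SST]). For weight two newforms of prime level, Brumer ([Br]) proved this under the generalized Riemann hypothesis (GRH). Kowalski–Michel ([KM]) removed the hypothesis, and Heath-Brown–Michel ([HM]) bounded an exponential moment. Analogous results were later obtained for Rankin–Selberg convolutions ([Ri]) and for Dirichlet twists of a modular form ([BFKMMS, Theorem 1.13]). A recent preprint ([O]) determines the mean rank of the quadratic twists of an elliptic curve.

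In all these works the varying form lives on $\mathbf{GL}_1$ or $\mathbf{GL}_2$. For groups of higher rank, the theorem of Shin–Templier ([ST]) on low-lying zeros bounds the average rank only under GRH. Second moments have been estimated on $\mathbf{GL}_n$ ([Bl]) and on $\mathbf{GSp}_4$ ([CLM]), but such estimates do not bound the rank. As far as we know, boundedness without GRH has been open for families on groups of arbitrarily large rank. In this paper we prove it for the standard $L$-functions of $\mathbf{SO}(2n+1)$, which have degree $2n$, for every $n$. Our average carries no harmonic weights.

### 1.1. Main results

Let $(V,Q)$ be a positive definite quadratic space over $\mathbb Q$ of dimension $m=2n+1\ge 3$, and set $\mathsf G=\mathbf{SO}(V)$. Fix a lattice $\mathcal L\subset V$ on which $Q$ is integral, and an irreducible unitary representation $(\xi,V_\xi)$ of $\mathsf G(\mathbb R)$. Let $D$ be twice the product of the primes at which $\mathcal L$ is not unimodular. Let $\mathbf K=\prod_p\mathbf K_p$ be the stabilizer of $\mathcal L$ in $\mathsf G(\mathbb A_f)$.

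For a prime $q\nmid D$, let $\mathbf K(q)\subset\mathbf K$ be the subgroup acting trivially on $\mathcal L/q\mathcal L$. The space of modular forms
$$
\mathcal M(q)=\{\varphi:\mathsf G(\mathbb A_f)/\mathbf K(q)\to V_\xi\mid \varphi(\gamma g)=\xi(\gamma)\varphi(g)\ \text{for }\gamma\in\mathsf G(\mathbb Q)\}
$$
has dimension $\asymp q^{n(2n+1)}$. Let $\mathcal B(q)$ be an orthonormal basis each of whose elements generates an irreducible automorphic representation.

Let $S$ be the set of primes dividing $Dq$. For $p\notin S$, let $x_p(\varphi)\in \mathbf{Sp}_{2n}(\mathbb C)$ be the Satake parameter of $\varphi$, and set
$$
L(s,\varphi)=\prod_{p\notin S}\det(1-x_p(\varphi)p^{-s})^{-1}.
$$

Let $\mathcal B^{\rm t}(q)$ be the set of $\varphi\in\mathcal B(q)$ whose Arthur parameter is trivial on $\mathbf{SL}_2(\mathbb C)$. We have $\#\mathcal B^{\rm t}(q)\sim\#\mathcal B(q)$ as $q\to\infty$ (Lemma 3.4). For such $\varphi$, the function $L(s,\varphi)$ is the partial $L$-function of a regular algebraic self-dual automorphic representation of $\mathbf{GL}_{2n}$. The omitted Euler factors have no zeros or poles on $\operatorname{Re}(s)>0$. Set
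$$
r(\varphi)=\operatorname{ord}_{s=1/2}L(s,\varphi).
$$

**Theorem 1.1.** *There exist constants $c,C>0$, depending only on $\mathcal L$ and $\xi$, such that for all primes $q\nmid D$,*
$$
\frac1{\#\mathcal B(q)}\sum_{\varphi\in\mathcal B^{\rm t}(q)}e^{c\,r(\varphi)}\le C .
$$
*In particular, the average of $r(\varphi)$ over $\mathcal B^{\rm t}(q)$ is bounded as $q\to\infty$.*

This follows from a statement on all the zeros near the centre. Let $Z(\varphi,T)$ be the number of zeros of $L(s,\varphi)$, with multiplicity, in the disc $|s-\frac12|\le T/\log q$.

**Theorem 1.2.** *There exist constants $c,C>0$, depending only on $\mathcal L$ and $\xi$, such that for $1\le T\le\frac18\log q$,*
$$
\frac1{\#\mathcal B(q)}\sum_{\varphi\in\mathcal B^{\rm t}(q)}e^{c\,Z(\varphi,T)}\le e^{CT}.
$$

For $p\nmid D$, let $Y_p$ be the space of conjugacy classes of the compact group $\mathbf{USp}(2n)$, and $\mu_p$ the spherical Plancherel measure of $\mathsf G(\mathbb Q_p)$ on it. For a finite set $P$ of such primes, let $(Y_P,\mu_P)$ be the product space.

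**Corollary 1.3.** *Let $U\subset Y_P$ be a Borel set with $\mu_P(U)>0$ and $\mu_P(\partial U)=0$. For all large primes $q$, the average of $r(\varphi)$ over those $\varphi\in\mathcal B^{\rm t}(q)$ with $(x_p(\varphi))_{p\in P}\in U$ is at most $C'\log(2/\mu_P(U))$. Here $C'$ depends only on $\mathcal L$ and $\xi$.*

The conjectural limit of the average rank is $1/2$; we make no attempt to optimize the constants. The analytic properties of $L(s,\varphi)$ are taken from the endoscopic classification (see [AGIKMS] for the status of its foundations). The classification is used only in Proposition 2.1 and Lemma 3.4. Without it, our proof gives the same bounds for the sum over all $\varphi$ satisfying the conclusion of Proposition 2.1.

### 1.2. Structure of paper

In §2 we recall the Hecke algebra and the standard $L$-functions. In §3 we prove a mean value formula for Dirichlet polynomials of length up to $q^{n+1/2}$ (Theorem 3.1), postponing the estimate of its error term. The conductor is $O(q^{2n})$, so there is room for a mollifier.

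Theorems 1.1 and 1.2 are proved in §4. Counting zeros by a mollified second moment is an idea of Selberg ([Se]), applied to analytic ranks in [KM] and [HM]. Corollary 1.3 is deduced in §5.

The last two sections contain the postponed estimates. The main terms are treated in §6, with a Fourier expansion of the cut-off as in [GT, Appendix D]. The error term is a count of congruent rational points, in the spirit of [SX]. In §7 we move this count to the split group $\mathbf{SO}(m,m)$ by the doubling embedding of [GPSR], and then average over lattices in the manner of Siegel and Rogers ([Ro]).

## 2. Preliminaries

Implied constants depend only on $\mathcal L$ and $\xi$ unless otherwise indicated. Finitely many $q$ can be absorbed into the constants of the theorems, so we assume throughout that $q$ is large.

### 2.1. Height functions

For $g\in\mathsf G(\mathbb A_f)$, set
$$
\operatorname{ht}(g)=\prod_p[\mathcal L_p:\mathcal L_p\cap g_p^{-1}\mathcal L_p].
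$$
This function is bi-$\mathbf K$-invariant, and
$$
\operatorname{ht}(gg')\le\operatorname{ht}(g)\operatorname{ht}(g'),\qquad \operatorname{ht}(g^{-1})=\operatorname{ht}(g).\tag{2.1}
$$

### 2.2. Hecke algebra

For $p\notin S$, the group $\mathsf G(\mathbb Q_p)$ is split and $\mathbf K_p$ is hyperspecial. Let $G^S$ be the restricted product of these groups, with $\mathbf K^S=\prod_{p\notin S}\mathbf K_p$ of volume $1$. Let $\mathcal H$ be the convolution algebra of compactly supported bi-$\mathbf K^S$-invariant functions on $G^S$.

The Satake transform $\widehat f$ of $f\in\mathcal H$ is a function of finitely many of the variables $x=(x_p)_{p\notin S}$. We write $\widehat f(\varphi)$ for its value at $(x_p(\varphi))_p$. Set $(Y,\mu)=\prod_{p\notin S}(Y_p,\mu_p)$. The Plancherel formula reads
$$
\int_Y\widehat f\,d\mu=f(1),\qquad \int_Y|\widehat f|^2d\mu=\|f\|_2^2.\tag{2.2}
$$

Define functions $\lambda(k)$ and $\lambda^*(k)$ of $x$ by
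$$
\sum_k\frac{\lambda(k)}{k^s}=\prod_{p\notin S}\det(1-x_pp^{-s})^{-1},\qquad
\sum_k\frac{\lambda^*(k)}{k^s}=\prod_{p\notin S}\det(1-x_pp^{-s}).
$$
On $Y$ both are bounded by the divisor function $d_{2n}(k)$.

Let $T(h)\in\mathcal H$ be the characteristic function of the elements of height $h$. The unramified doubling identity ([GPSR, Part A], [LR]) is the following equality of formal Dirichlet series:
$$
\sum_k\frac{\lambda(k)}{k^{1/2+u}}=\prod_{j=1}^n\zeta^S(2u+2j)\times\sum_h\frac{\widehat{T(h)}}{h^{n+u}}.\tag{2.3}
$$
Here $\zeta^S$ is the Riemann zeta function without its factors at $S$.

We note two consequences. First, $\operatorname{tr}x_p=p^{1/2-n}\widehat{T(p)}$, so (2.2) gives
$$
\int_{Y_p}\operatorname{tr}x_p\,d\mu_p=0.\tag{2.4}
$$
Second, evaluate (2.3) at $u=n+\frac12$ for the trivial representation, whose parameter has the eigenvalues $p^{\pm(j-1/2)}$ $(1\le j\le n)$. The left-hand side converges, and hence
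$$
\operatorname{vol}\{g\in G^S\mid\operatorname{ht}(g)\le y\}\ll y^{2n+1/2}.\tag{2.5}
$$

### 2.3. Standard $L$-functions

We use the following facts from the endoscopic classification ([A]; for inner forms see [I] and [Sh]). Let $\pi$ be the representation generated by $\varphi\in\mathcal B(q)$.

* It has an Arthur parameter $\boxplus_i\,\Pi_i\boxtimes[d_i]$. Here $\Pi_i$ is a self-dual cuspidal representation of $\mathbf{GL}_{m_i}(\mathbb A)$, and $\sum m_id_i=2n$.
* For $p\notin S$, the eigenvalues of $x_p(\varphi)$ are the Satake parameters of the $\Pi_{i,p}$ multiplied by $p^{(d_i+1)/2-j}$ $(1\le j\le d_i)$.
* By definition, $\varphi\in\mathcal B^{\rm t}(q)$ if all $d_i=1$. In this case each $\Pi_i$ is of symplectic type. Moreover, with $\Pi=\boxplus_i\Pi_i$, the component $\pi_v$ lies in the $L$-packet attached to $\Pi_v$ at every place $v$.

Let $a_1>\dots>a_n>0$, with $a_j\in\frac12+\mathbb Z$, be the infinitesimal character of $\xi$. Set $L_\infty(s)=\prod_j\Gamma_{\mathbb C}(s+a_j)$.

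**Proposition 2.1.** *Let $\varphi\in\mathcal B^{\rm t}(q)$. Then $x_p(\varphi)\in Y_p$ for all $p\notin S$. There exist a sign $\varepsilon_\varphi$, an integer $N_\varphi=q^eN'$ with $0\le e\le 2n$ and $N'\ll1$, and a function*
$$
L_S(s,\varphi)=\prod_{p\in S}\prod_{i=1}^{2n}(1-\alpha_{p,i}p^{-s})^{-1},\qquad|\alpha_{p,i}|\le1,
$$
*with the following property. The function $N_\varphi^{s/2}L_\infty(s)L_S(s,\varphi)L(s,\varphi)$ is entire, is bounded in vertical strips, and is multiplied by $\varepsilon_\varphi$ under $s\mapsto1-s$.*

*Proof.* Each $\Pi_i$ is self-dual and regular algebraic. By [Ca, Theorem 1.2], a conjugate self-dual regular algebraic cuspidal representation over a CM field is tempered at every finite place. Applying this to suitable quadratic base changes, we see that every $\Pi_p$, and hence every $\pi_p$, is tempered.

The $m_i$ are even, so the completed $L$-function of $\Pi$ has the stated form and analytic properties, with $N_\varphi$ the conductor of $\Pi$. It remains to bound this conductor.

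Let $p\mid D$. The representation $\pi_p$ is a summand of a representation induced from a discrete series of a Levi subgroup, and has the same parameter. Since $\pi_p^{\mathbf K_p}\ne0$, only finitely many discrete series occur up to unramified twist ([W, Théorème VIII.1.2]). Thus the conductor at $p$ is bounded.

At $q$, the representation $\pi_q$ has depth zero, and so does its supercuspidal support ([MP]). Depth zero supercuspidal representations of general linear groups have tamely ramified parameters. The same holds for classical groups in odd residual characteristic ([LS]). The restriction of a parameter to inertia is determined by the supercuspidal support ([Mo]). Hence the parameter of $\Pi_q$ is tame, and its conductor exponent is at most its dimension $2n$. $\square$

The usual local count of zeros ([IK, Proposition 5.7]) now gives
$$
Z(\varphi,T)\ll\log(2N_\varphi)\ll\log q,\qquad T\le\tfrac18\log q.\tag{2.6}
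$$

## 3. A mean value formula

### 3.1. The spectral and geometric expansions

**Theorem 3.1.** *Let $1\le X\le q^{n+1/2}$ and $B>0$. Suppose that $f\in\mathcal H$ is supported on $\operatorname{ht}(g)\le X$ and satisfies $|f(g)|\le B\operatorname{ht}(g)^{-n}$. Then*
$$
\frac1{\#\mathcal B(q)}\sum_{\varphi\in\mathcal B(q)}|\widehat f(\varphi)|^2=\int_Y|\widehat f|^2d\mu+O\Bigl(\frac{B^2X^2}{q^{2n+1}}\Bigr).
$$

Let $\mathcal N(X_1,X_2)$ be the number of pairs $(\gamma_1,\gamma_2)$ of distinct elements of $\mathsf G(\mathbb Q)\cap\mathbf K_q$ which act in the same way on $\mathcal L/q\mathcal L$ and satisfy $\operatorname{ht}(\gamma_i)\le X_i$. The following is proved in §7.

**Proposition 3.2.** *For $X_1,X_2\ge1$,*
$$
\mathcal N(X_1,X_2)\ll(X_1X_2)^n\sum_{j=1}^n\Bigl(\frac{X_1X_2}{q^{2n+1}}\Bigr)^j .
$$

*Proof of Theorem 3.1.* Fix representatives $g_1,\dots,g_h$ of $\mathsf G(\mathbb Q)\backslash\mathsf G(\mathbb A_f)/\mathbf K$, each with finitely many non-trivial components. Their $q$-components are trivial because $q$ is large.

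Choose a set $\mathcal R$ of representatives of $\mathsf G(\mathbb Q)\backslash\mathsf G(\mathbb A_f)/\mathbf K(q)$ among the elements $g_ik$, where $k\in\mathbf K_q$ runs over representatives of $\mathbf K/\mathbf K(q)$. By Minkowski's lemma, the finite groups $\mathsf G(\mathbb Q)\cap g\mathbf K(q)g^{-1}$ are trivial. Thus $\mathcal M(q)\cong V_\xi^{\mathcal R}$, and
$$
\#\mathcal B(q)=\#\mathcal R\cdot\dim\xi\asymp[\mathbf K:\mathbf K(q)].
$$

Let $F$ be the product of $f$ and the characteristic function of the $S$-part of $\mathbf K(q)$. The Hecke operator of $f$ on $V_\xi^{\mathcal R}$ has the matrix entries
$$
\sum_{\gamma\in\mathsf G(\mathbb Q)}F(g^{-1}\gamma g')\,\xi(\gamma),\qquad g,g'\in\mathcal R.
$$
Computing its Hilbert–Schmidt norm in two ways, we get
$$
\sum_{\varphi\in\mathcal B(q)}|\widehat f(\varphi)|^2=\sum_{g,g'\in\mathcal R}\ \sum_{\gamma_1,\gamma_2}F(g^{-1}\gamma_1g')\,\overline{F(g^{-1}\gamma_2g')}\,\operatorname{tr}\xi(\gamma_1\gamma_2^{-1}).
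$$

For fixed $g$, the elements $g^{-1}\gamma g'$ represent each coset in $\mathsf G(\mathbb A_f)/\mathbf K(q)$ exactly once. Hence the terms with $\gamma_1=\gamma_2$ contribute $\#\mathcal B(q)\|f\|_2^2$. By (2.2), this is the main term.

Consider a non-zero term with $\gamma_1\neq\gamma_2$, and write $g=g_ik$ and $g'=g_{i'}k'$. The condition at $q$ says that $\gamma_1$ and $\gamma_2$ lie in $\mathbf K_q$ and are both congruent to $kk'^{-1}$ modulo $q$. So a given pair $(\gamma_1,\gamma_2)$ occurs for at most $h^2[\mathbf K:\mathbf K(q)]$ pairs $(g,g')$.

The components of $g^{-1}\gamma_lg'$ at $S$ have height $1$, and $\operatorname{ht}(g^{-1}\gamma_lg')\asymp\operatorname{ht}(\gamma_l)$ by (2.1). Therefore these terms contribute
$$
\ll\#\mathcal B(q)\,B^2\sum_{X_1,X_2\ll X}(X_1X_2)^{-n}\mathcal N(X_1,X_2),
$$
where $X_1,X_2$ run over powers of $2$. By Proposition 3.2, the last sum is $O(X^2q^{-2n-1})$. $\square$

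### 3.2. Dirichlet polynomials

Set $\theta=1/(16n+16)$.

**Lemma 3.3.** *Let $|a_k|\le1$ and $|b_k|\le1$, and set*
$$
A=\sum_{k\le q^{n+1/4}}a_k\frac{\lambda(k)}{\sqrt k},\qquad M=\sum_{k\le q^\theta}b_k\frac{\lambda^*(k)}{\sqrt k}.
$$
*Then, for $\delta\in\{0,1\}$,*
$$
\frac1{\#\mathcal B(q)}\sum_{\varphi\in\mathcal B(q)}|(AM)(\varphi)-\delta|^2=\int_Y|AM-\delta|^2d\mu+O(q^{-1/4}).
$$

*Proof.* Put $y=q^\theta$. By (2.3),
$$
\frac{\lambda(k)}{\sqrt k}=\sum_{d^2h=k}\beta(d)h^{-n}\widehat{T(h)},\qquad\beta(d)\ge0,\quad\sum_d\beta(d)\le\prod_{j=1}^n\zeta(2j).
$$
Hence $A=\widehat{f_1}$, where $f_1$ is supported on $\operatorname{ht}\le q^{n+1/4}$ and $f_1\ll\operatorname{ht}^{-n}$.

The function $\lambda^*(k)$ is a linear combination of products $\lambda(k_1)\cdots\lambda(k_l)$ with $k_1\cdots k_l=k$. By (2.1), it follows that $M=\widehat{f_2}$ with $f_2$ supported on $\operatorname{ht}\le y$. By (2.2), $\|f_2\|_2\le\sup_Y|M|\ll y^{3/4}$. Then (2.5) and the Cauchy–Schwarz inequality give $\|f_2\|_1\ll y^{n+1}$.

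Using (2.1) again, we see that $f_1*f_2-\delta T(1)$ is $O(y^{2n+1}\operatorname{ht}^{-n})$ and is supported on $\operatorname{ht}\le q^{n+1/4}y$. Theorem 3.1 applies, with the error $O(y^{4n+4}q^{-1/2})=O(q^{-1/4})$. $\square$

### 3.3. Equidistribution of Satake parameters

The next lemma is of a well-known type (*cf.* [ST]).

**Lemma 3.4.** *As $q\to\infty$, we have $\#\mathcal B^{\rm t}(q)\sim\#\mathcal B(q)$. For a fixed finite set $P$ of primes not dividing $D$, the points $(x_p(\varphi))_{p\in P}$, $\varphi\in\mathcal B^{\rm t}(q)$, become equidistributed in $(Y_P,\mu_P)$.*

*Proof.* We may suppose that $P$ is non-empty. The parameters at $P$ of unitary spherical representations form a compact set. On this set the Satake transforms form a unital algebra which separates points and is stable under complex conjugation.

Apply Theorem 3.1 to fixed functions $f$ and polarize. This shows that the average of $\widehat f$ over $\mathcal B(q)$ tends to $\int\widehat f\,d\mu_P$. By the Stone–Weierstrass theorem, the parameters of $\mathcal B(q)$ become equidistributed for $\mu_P$.

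Fix $p\in P$. If $\varphi\notin\mathcal B^{\rm t}(q)$, then some $d_i\ge2$, so two eigenvalues of $x_p(\varphi)$ have ratio $p$. This is a closed condition which no point of $Y_P$ satisfies. Hence such $\varphi$ have proportion $o(1)$, and both assertions follow. $\square$

## 4. Proof of the main theorem

Set $\ell=\log q$. We use the variable $z$ defined by $s=\frac12+z/\ell$.

If $q\nmid N_\varphi$, then $Z(\varphi,T)\ll1$ by (2.6). It therefore suffices to treat
$$
\mathcal B^*=\{\varphi\in\mathcal B^{\rm t}(q)\mid q\text{ divides }N_\varphi\}.
$$
For a function $\Phi$ on $\mathcal B^*$, set
$$
\|\Phi\|_*^2=\frac1{\#\mathcal B(q)}\sum_{\varphi\in\mathcal B^*}|\Phi(\varphi)|^2.
$$

### 4.1. Mollified moments

Fix smooth functions $F_1,F_2:\mathbb R\to[0,1]$ as follows:

* $F_1=1$ on $(-\infty,n+\frac18]$, and $F_1=0$ on $[n+\frac14,\infty)$;
* $F_2=1$ on $(-\infty,\frac\theta2]$, and $F_2=0$ on $[\theta,\infty)$.

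Define
$$
A(z)=\sum_k\frac{\lambda(k)}{k^{1/2+z/\ell}}F_1\Bigl(\frac{\log k}\ell\Bigr),\qquad
M(z)=\sum_k\frac{\lambda^*(k)}{k^{1/2+z/\ell}}F_2\Bigl(\frac{\log k}\ell\Bigr).
$$
We regard these as functions on $Y$ or on $\mathcal B^*$. The following is proved in §6.

**Proposition 4.1.** *There is a constant $C_1>0$ such that, for $\kappa\ge2$ and $\operatorname{Re}(z)\ge2$,*
$$
\|A(z)M(\kappa)\|_{L^2(\mu)}\ll(\kappa|z|)^{C_1},\qquad\|A(\kappa)M(\kappa)-1\|_{L^2(\mu)}\ll e^{-\theta\kappa/5}.
$$

From now on let $3\le\kappa\le\ell/4$. Then $q^{-1/8}\le e^{-\kappa/2}$, so Lemma 3.3 and Proposition 4.1 give, for $\operatorname{Re}(z)\ge2$,
$$
\|A(z)M(\kappa)\|_*\ll(\kappa|z|)^{C_1},\qquad\|A(\kappa)M(\kappa)-1\|_*\ll e^{-\theta\kappa/5}.\tag{4.1}
$$

### 4.2. Functional equations

For $\varphi\in\mathcal B^*$, set
$$
\mathcal G(z)=N_\varphi^{z/2\ell}L_\infty(\tfrac12+\tfrac z\ell)L_S(\tfrac12+\tfrac z\ell,\varphi),\qquad\Lambda(z)=\mathcal G(z)L(\tfrac12+\tfrac z\ell,\varphi).
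$$
By Proposition 2.1, $\Lambda$ is entire and $\Lambda(z)=\varepsilon_\varphi\Lambda(-z)$. The function $\mathcal G$ is holomorphic and non-zero on $\operatorname{Re}(z)>-\ell/2$.

We have $|L_S(s,\varphi)|\asymp1$ on $\operatorname{Re}(s)\ge\frac12$, and $q\le N_\varphi\ll q^{2n}$. Put $B_0=16(n+3)$. Then, uniformly in $\varphi$,
$$
|\mathcal G(w)|\ll e^{n\operatorname{Re}(w)}\quad(0\le\operatorname{Re}(w)\le B_0\ell),\qquad|\mathcal G(\kappa)|\gg e^{\kappa/2}.\tag{4.2}
$$

Fix an even smooth function $\omega$ supported in $(-\frac1{16},\frac1{16})$ with integral $1$, and set $H(w)=\int\omega(t)e^{wt}dt$. Then $H$ is even and entire, and $H(0)=1$. For every $B>0$,
$$
H(w)\ll_Be^{|\operatorname{Re}(w)|/16}(1+|w|)^{-B}.\tag{4.3}
$$
Define
$$
J(z)=\frac1{2\pi i}\int_{\operatorname{Re}(w)=b}\mathcal G(w)A(w)H(w-z)\frac{dw}{w-z},\qquad b>\max(0,\operatorname{Re}(z)).
$$
The integral is independent of $b$.

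**Lemma 4.2.** *For $|z|\le\ell$, we have $\Lambda(z)=J(z)+\varepsilon_\varphi J(-z)+O(q^{-2})$.*

*Proof.* Let $I(z)$ be the same integral with $\Lambda(w)$ in place of $\mathcal G(w)A(w)$. The residue theorem and the functional equation give $\Lambda(z)=I(z)+\varepsilon_\varphi I(-z)$.

To compare $I$ with $J$, take $b=B_0\ell$. On this line,
$$
L(\tfrac12+\tfrac w\ell,\varphi)-A(w)\ll\sum_{k>q^{n+1/8}}d_{2n}(k)k^{-1/2-B_0}\ll q^{(n+1/8)(1-B_0)}.
$$
By (4.2) and (4.3),
$$
I(\pm z)-J(\pm z)\ll q^{nB_0+(n+1/8)(1-B_0)+(B_0+1)/16}\ll q^{-2}.\qquad\square
$$

**Lemma 4.3.** *We have*
$$
\Bigl\|\frac{\Lambda(\kappa)M(\kappa)}{\mathcal G(\kappa)}-1\Bigr\|_*\ll e^{-\theta\kappa/5},\tag{4.4}
$$
$$
\|\Lambda(z)M(\kappa)\|_*\ll e^{(4n+1)\kappa}\qquad(|z|\le3\kappa).\tag{4.5}
$$

*Proof.* Since $M(\kappa)\ll q^\theta$ on $\mathcal B^*$, the error in Lemma 4.2 is $O(q^{-1})$ after multiplication by $M(\kappa)$.

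In $J(\kappa)$ and $J(-\kappa)$, move the contour to $\operatorname{Re}(w)=2$. The only pole crossed is $w=\kappa$ in $J(\kappa)$, with residue $\mathcal G(\kappa)A(\kappa)$. By (4.2) and (4.3), uniformly in $\varphi$,
$$
\frac{\Lambda(\kappa)M(\kappa)}{\mathcal G(\kappa)}-A(\kappa)M(\kappa)\ll e^{-7\kappa/16}\int_{\mathbb R}\frac{|A(2+it)M(\kappa)|}{(1+|t|)^{C_1+2}}dt+e^{-\kappa/2}q^{-1}.
$$
Minkowski's inequality and (4.1) now give (4.4).

For (4.5), take $b=4\kappa$ in $J(\pm z)$. On this line $\kappa\le\operatorname{Re}(w\mp z)\le7\kappa$. By (4.1)–(4.3) and Minkowski's inequality,
$$
\|J(\pm z)M(\kappa)\|_*\ll\kappa^{2C_1}e^{4n\kappa+7\kappa/16}\ll e^{(4n+1)\kappa}.\qquad\square
$$

### 4.3. Proof of Theorems 1.1 and 1.2

Let $\mathcal E\subset\mathcal B^*$ be the set where $|\Lambda(\kappa)M(\kappa)|<\frac12|\mathcal G(\kappa)|$. By (4.4),
$$
\#\mathcal E\ll e^{-2\theta\kappa/5}\,\#\mathcal B(q).
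$$
Outside $\mathcal E$ we have $|\Lambda(\kappa)M(\kappa)|\gg1$, by (4.2).

For $\varphi\in\mathcal B^*\setminus\mathcal E$, apply Jensen's formula to the entire function $z\mapsto\Lambda(z)M(\kappa)$ on the disc $|z-\kappa|\le2\kappa$. The zeros counted by $Z(\varphi,\kappa/2)$ are zeros of $\Lambda$ with $|z-\kappa|\le3\kappa/2$, so each of them contributes at least $\log\frac43$. Since $(4/3)^2>e^{1/2}$, the convexity of the exponential gives
$$
e^{Z(\varphi,\kappa/2)/2}\le\frac1{2\pi}\int_0^{2\pi}\frac{|\Lambda(\kappa+2\kappa e^{i\alpha})M(\kappa)|^2}{|\Lambda(\kappa)M(\kappa)|^2}\,d\alpha .
$$
By (4.5), the sum of the right-hand side over $\mathcal B^*\setminus\mathcal E$ is $O(e^{(8n+2)\kappa}\#\mathcal B(q))$. With $C_2=16n+6$, we conclude that
$$
\frac{\#\{\varphi\in\mathcal B^*\mid Z(\varphi,\kappa/2)\ge C_2\kappa\}}{\#\mathcal B(q)}\ll e^{-2\theta\kappa/5}+e^{-\kappa},\qquad3\le\kappa\le\ell/4.\tag{4.6}
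$$

Now let $1\le T\le\ell/8$ and $R\ge3C_2T$, and take $\kappa=\min(R/C_2,\ell/4)$. Then $\kappa\ge\max(3,2T)$, and $Z(\varphi,T)\ge R$ implies $Z(\varphi,\kappa/2)\ge C_2\kappa$. By (2.6), no such $\varphi$ exists unless $R\ll\ell$, in which case $\kappa\gg R$. Thus (4.6) yields a constant $c>0$ such that
$$
\#\{\varphi\in\mathcal B^*\mid Z(\varphi,T)\ge R\}\ll e^{-2cR}\,\#\mathcal B(q),\qquad R\ge3C_2T.
$$
Summing over the integers $R$, we obtain
$$
\frac1{\#\mathcal B(q)}\sum_{\varphi\in\mathcal B^*}e^{cZ(\varphi,T)}\le e^{3cC_2T}+O(1).
$$
This proves Theorem 1.2. Theorem 1.1 follows because $r(\varphi)\le Z(\varphi,1)$. $\square$

## 5. An application

We prove Corollary 1.3. Let $\mathcal B_U$ be the set of forms in question. By Lemma 3.4, $\#\mathcal B_U\ge\frac12\mu_P(U)\#\mathcal B(q)$ for large $q$. By convexity and Theorem 1.1,
$$
\exp\Bigl(\frac c{\#\mathcal B_U}\sum_{\varphi\in\mathcal B_U}r(\varphi)\Bigr)\le\frac1{\#\mathcal B_U}\sum_{\varphi\in\mathcal B_U}e^{cr(\varphi)}\le\frac{2C}{\mu_P(U)}.
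$$
Taking logarithms finishes the proof. $\square$

## 6. Estimates of the main terms

In this section we prove Proposition 4.1. We write $\|\cdot\|_4$ for the norm of $L^4(Y,\mu)$. Consider the finite Euler product
$$
E(z)=\prod_{p\notin S,\ p\le q^{n+1/4}}\det(1-x_pp^{-1/2-z/\ell})^{-1},\qquad x\in Y.
$$
The Dirichlet series of $E(z)^{\pm1}$ converge absolutely on $\operatorname{Re}(z)\ge0$.

**Lemma 6.1.** *There is a positive integer $C_1$, depending only on $n$, such that*
$$
\|(E(z)/E(1))^{\pm1}\|_4\ll|z|^{C_1},\qquad\operatorname{Re}(z)\ge1.
$$

*Proof.* Put $\eta_p=\min(1,|z|\log p/\ell)$. For $j\ge1$,
$$
|p^{-jz/\ell}-p^{-j/\ell}|\le2j\eta_pp^{-j/\ell}.
$$
Hence the logarithm of the $p$-factor of $E(z)/E(1)$ has the form
$$
c_p\operatorname{tr}x_p+O(\eta_pp^{-1-1/\ell}),
$$
where $c_p\ll\eta_pp^{-1/2-1/\ell}$ is independent of $x_p$.

Expand the exponential and use (2.4). The $\pm4$-th power of the absolute value of this factor then has integral $1+O(\eta_pp^{-1-1/\ell})$ over $Y_p$. Since $\mu$ is a product measure, it remains to show that
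$$
\sum_p\eta_pp^{-1-1/\ell}\le\log|z|+O(1).
$$
This follows from Mertens' estimates. The ranges $\log p\le\ell/|z|$ and $\log p>\ell$ each contribute $O(1)$, and the range between them contributes at most $\log|z|+O(1)$. $\square$

*Proof of Proposition 4.1.* Let $\sigma\ge1$ and $j\in\{1,2\}$. The function $(1-F_j(v))e^{-\sigma v}$ is a Schwartz function supported on $v\ge\theta/2$. Its $l$-th derivative has $L^1$-norm $O_l(\sigma^le^{-\theta\sigma/2})$. By Fourier inversion,
$$
1-F_j(v)=\int_{\mathbb R}g_{j,\sigma}(t)e^{(\sigma+it)v}dt,\qquad\int_{\mathbb R}|g_{j,\sigma}(t)|(1+|t|)^{C_1}dt\ll\sigma^{C_1+2}e^{-\theta\sigma/2}.
$$
Substituting $v=\log k/\ell$, we obtain, for $\operatorname{Re}(z)\ge\sigma+1$,
$$
E(z)-A(z)=\int_{\mathbb R}g_{1,\sigma}(t)E(z-\sigma-it)\,dt,
$$
$$
E(z)^{-1}-M(z)=\int_{\mathbb R}g_{2,\sigma}(t)E(z-\sigma-it)^{-1}dt.
$$
By Lemma 6.1 and Minkowski's inequality,
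$$
\Bigl\|\frac{E(z)-A(z)}{E(1)}\Bigr\|_4+\bigl\|(E(z)^{-1}-M(z))E(1)\bigr\|_4\ll|z|^{C_1}\sigma^{C_1+2}e^{-\theta\sigma/2}.\tag{6.1}
$$

Take $\sigma=1$. Together with Lemma 6.1, this shows that $\|A(z)/E(1)\|_4$ and $\|M(z)E(1)\|_4$ are $O(|z|^{C_1})$ on $\operatorname{Re}(z)\ge2$. The first assertion follows by Hölder's inequality.

For the second assertion, write
$$
A(\kappa)M(\kappa)-1=\frac{A(\kappa)-E(\kappa)}{E(1)}\cdot M(\kappa)E(1)+\frac{E(\kappa)}{E(1)}\cdot\bigl(M(\kappa)-E(\kappa)^{-1}\bigr)E(1).
$$
Apply Hölder's inequality, and (6.1) with $\sigma=\kappa/2$. The $L^2$-norm is $O(\kappa^{3C_1+2}e^{-\theta\kappa/4})=O(e^{-\theta\kappa/5})$. $\square$

## 7. Error term estimates

In this section we prove Proposition 3.2.

### 7.1. The doubled space

Let $W=V\oplus V$ with the split quadratic form $Q\oplus(-Q)$, and set $\mathsf H=\mathbf{SO}(W)$. For $\gamma\in\mathsf G(\mathbb Q)$, the graph $U_\gamma=\{(v,\gamma v)\}$ is a maximal isotropic subspace. Fix a hyperbolic basis $e_1,\dots,e_m,f_1,\dots,f_m$ of $W$ such that the $e_i$ span the graph of the identity.

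This basis defines a norm $\|\cdot\|_v$ on $\bigwedge^mW_v$ at each place $v$: the maximum norm if $v<\infty$, and the Euclidean norm if $v=\infty$. These norms are invariant under the standard maximal compact subgroup $\mathbf K_{\mathsf H}$ of $\mathsf H(\mathbb A)$. For a rational $m$-dimensional subspace $U$ with Plücker vector $w_U$, and for $g\in\mathsf H(\mathbb A)$, set
$$
\operatorname{Ht}_g(U)=\prod_v\|g_v^{-1}w_U\|_v .
$$
We say that $U$ and $U'$ are *$g$-congruent* if $g_q^{-1}U_q\cap\mathbb Z_q^{2m}$ and $g_q^{-1}U'_q\cap\mathbb Z_q^{2m}$ have the same image in $\mathbb F_q^{2m}$.

The number $\operatorname{Ht}_1(U)$ is the covolume of $U\cap\mathbb Z^{2m}$. It changes by a bounded factor if we use instead the lattice $\mathcal L\oplus\mathcal L$ and the metric $Q\oplus Q$. Since
$$
U_\gamma\cap(\mathcal L\oplus\mathcal L)=\{(v,\gamma v)\mid v\in\mathcal L\cap\gamma^{-1}\mathcal L\},
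$$
we get
$$
\operatorname{Ht}_1(U_\gamma)\asymp\operatorname{ht}(\gamma).\tag{7.1}
$$

Let $(\gamma_1,\gamma_2)$ be counted by $\mathcal N(X_1,X_2)$. For large $q$ the two lattices agree at $q$, so $U_{\gamma_1}$ and $U_{\gamma_2}$ are $1$-congruent. Their intersection is isomorphic to the fixed space of the non-trivial rotation $\gamma_1^{-1}\gamma_2$. It therefore has dimension $m-2j$ for some $1\le j\le n$.

### 7.2. Orbit decomposition

Fix $j$ and put $k=m-2j\ge1$. Set
$$
I=\langle e_1,\dots,e_k\rangle,\qquad U^+=I+\langle e_{k+1},\dots,e_m\rangle,\qquad U^-=I+\langle f_{k+1},\dots,f_m\rangle.
$$
Let $\mathcal O_j$ be the $\mathsf H(\mathbb Q)$-orbit of $(U^+,U^-)$.

If $U_{\gamma_1}\cap U_{\gamma_2}$ has dimension $k$, then $(U_{\gamma_1},U_{\gamma_2})\in\mathcal O_j$. Indeed, Witt's theorem gives an element of $\mathbf O(W)(\mathbb Q)$ carrying $(U^+,U^-)$ to this pair. This element lies in $\mathsf H(\mathbb Q)$, because $U_{\gamma_1}\cap U^+$ has even codimension in $U^+$.

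The stabilizer of $(U^+,U^-)$ is
$$
\mathsf R=\mathsf N_I\rtimes(\mathbf{GL}_k\times\mathbf{GL}_{2j}),
$$
where $\mathsf N_I$ is the unipotent radical of the stabilizer of $I$.

Let $\Theta_j(g;X_1,X_2)$ be the number of $g$-congruent pairs $(U,U')\in\mathcal O_j$ with $\operatorname{Ht}_g(U)\le X_1$ and $\operatorname{Ht}_g(U')\le X_2$. It is left $\mathsf H(\mathbb Q)$-invariant in $g$.

Let $\Omega$ be the product of a fixed compact neighbourhood of $1$ in $\mathsf H(\mathbb R)$ and the finite part of $\mathbf K_{\mathsf H}$. For $g\in\Omega$, $g$-congruence coincides with $1$-congruence, and $\operatorname{Ht}_g\asymp\operatorname{Ht}_1$. The image of $\Omega$ in $\mathsf H(\mathbb Q)\backslash\mathsf H(\mathbb A)$ has a positive measure independent of $q$. Hence, by (7.1), there is a constant $C_3$ such that
$$
\mathcal N(X_1,X_2)\ll\sum_{j=1}^n\int_{\mathsf H(\mathbb Q)\backslash\mathsf H(\mathbb A)}\Theta_j(g;C_3X_1,C_3X_2)\,dg.\tag{7.2}
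$$

### 7.3. Computation of the orbital integrals

Proposition 3.2 follows from (7.2) and the next lemma.

**Lemma 7.1.** *For $1\le j\le n$,*
$$
\int_{\mathsf H(\mathbb Q)\backslash\mathsf H(\mathbb A)}\Theta_j(g;X_1,X_2)\,dg\ll(X_1X_2)^{n+j}q^{-j(2n+1)}.
$$

*Proof.* All the terms are non-negative, so we may unfold. The integral is the measure of the set of $g\in\mathsf R(\mathbb Q)\backslash\mathsf H(\mathbb A)$ such that $\operatorname{Ht}_g(U^+)\le X_1$, $\operatorname{Ht}_g(U^-)\le X_2$, and $U^+,U^-$ are $g$-congruent.

Let $\operatorname{Alt}$ be the space of alternating matrices of degree $2j$. We view $\beta\in\operatorname{Alt}$ as a map from $\langle f_{k+1},\dots,f_m\rangle$ to $\langle e_{k+1},\dots,e_m\rangle$. Let $\mathsf n(\beta)\in\mathsf H$ send $f_i$ to $f_i+\beta f_i$ for $i>k$ and fix the other basis vectors.

The Iwasawa decomposition for the stabilizer of the flag $I\subset U^+$ lets us write
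$$
g=u\,(b_1,b_2)\,\mathsf n(\beta)\,\mathsf k,
$$
with $u\in\mathsf N_I(\mathbb A)$, $(b_1,b_2)\in\mathbf{GL}_k(\mathbb A)\times\mathbf{GL}_{2j}(\mathbb A)$, $\beta\in\operatorname{Alt}(\mathbb A)$ and $\mathsf k\in\mathbf K_{\mathsf H}$.

The graded pieces of $\operatorname{Lie}\mathsf N_I$ are $I\otimes(I^\perp/I)$ and $\bigwedge^2I$. So $(b_1,b_2)$ acts on this Lie algebra with determinant
$$
(\det b_1)^{4j+k-1}=(\det b_1)^{2n+2j}.
$$
Setting $t_i=|\det b_i|_{\mathbb A}^{-1}$, we therefore have
$$
dg=t_1^{2n+2j}\,du\,db_1\,db_2\,d\beta\,d\mathsf k .
$$

In these coordinates the two heights are
$$
h_1:=\operatorname{Ht}_g(U^+)=t_1t_2,\qquad h_2:=\operatorname{Ht}_g(U^-)=t_1t_2^{-1}\Delta(\beta),
$$
where $\Delta=\prod_v\Delta_v$ and $\Delta_v(\beta)=\|\mathsf n(-\beta_v)w_{U^-}\|_v$. For $v<\infty$, the number $\Delta_v(\beta)$ is the largest absolute value of a minor of $\beta_v$, the empty minor $1$ included. The subspaces $U^\pm$ are $g$-congruent if and only if $\beta_q$ belongs to
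$$
\mathcal C=\{\beta\in\operatorname{Alt}(\mathbb Q_q)\mid\det\beta\ne0,\ \beta^{-1}\in q\,\mathbf M_{2j}(\mathbb Z_q)\}.
$$

The quotients $\mathsf N_I(\mathbb Q)\backslash\mathsf N_I(\mathbb A)$ and $\mathbf{GL}_d(\mathbb Q)\backslash\mathbf{GL}_d(\mathbb A)^1$ have finite volume. Since $t_1^2=h_1h_2/\Delta(\beta)$, our integral is a constant independent of $q$ times
$$
\int_0^{X_1}\!\!\int_0^{X_2}(h_1h_2)^{n+j}\frac{dh_2}{h_2}\frac{dh_1}{h_1}\times\int_{\substack{\beta\in\operatorname{Alt}(\mathbb A)\\\beta_q\in\mathcal C}}\Delta(\beta)^{-(n+j)}d\beta.\tag{7.3}
$$
The first factor is $O((X_1X_2)^{n+j})$.

Without the condition at $q$, the second factor is $\int_{\operatorname{Alt}(\mathbb A)}\Delta^{-\sigma}d\beta$ at $\sigma=n+j$. This is the spherical intertwining integral for the Siegel parabolic subgroup of $\mathbf{SO}(2j,2j)$. By the Gindikin–Karpelevich formula, its factor at a prime $p$ is
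$$
\prod_{i=0}^{j-1}\frac{\zeta_p(2\sigma-2j+1-2i)}{\zeta_p(2\sigma-2i)},
$$
and the adelic integral converges for $\sigma>2j-1$. Since $n+j\ge2j$, it is finite in our case.

It remains to estimate the effect of the condition at $q$. For $\beta\in\mathcal C$, put $\beta'=q\beta$. Both $\beta^{-1}$ and $\beta'^{-1}$ are integral, so the largest minor of each of $\beta$ and $\beta'$ is its determinant. Hence $\Delta_q(\beta)=q^{2j}\Delta_q(\beta')$. Moreover $d\beta=q^{j(2j-1)}d\beta'$. Therefore
$$
\int_{\mathcal C}\Delta_q^{-(n+j)}d\beta\le q^{j(2j-1)-2j(n+j)}\int_{\operatorname{Alt}(\mathbb Q_q)}\Delta_q^{-(n+j)}d\beta'.
$$
The exponent of $q$ equals $-j(2n+1)$. Thus the second factor in (7.3) is $O(q^{-j(2n+1)})$, as required. $\square$
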